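\documentclass[12pt, reqno]{amsart}

\usepackage{amssymb, amsmath, amsthm}
\usepackage{geometry}
\usepackage{tikz}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\del}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\FH}{\widehat{H}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Sharp uniqueness for quadratic derivative NLW in 2D]{The sharp uniqueness threshold for quadratic derivative nonlinear wave equations in 2D}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study uniqueness for systems of nonlinear wave equations with quadratic derivative nonlinearities. In two space dimensions, we show that solutions in $C_t(H^s\times H^{s-1})$ are determined by their data, for every such system, if and only if $s\geq\frac74$. This is $\frac34$ of a derivative above scaling. The counterexamples exist in every dimension $n\geq2$, and in the Fourier-Lebesgue spaces $\FH^r_s$ for all $s<1+\frac{n+1}{2r}$. Thus uniqueness fails immediately below the well-posedness ranges of Grigoryan-Tanguay in 2D and of Gr\"unrock in 3D. We also prove that a scalar equation in 2D has a nonzero bounded solution with compact support in space-time exactly when its nonlinearity changes sign on the light cone. Such solutions can be taken of subcritical regularity. For these equations every compactly supported datum in the critical space $H^1\times L^2$ has infinitely many global solutions.
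\end{abstract}

\maketitle

\section{Introduction}
We study the Cauchy problem for systems of quadratic derivative nonlinear wave equations (NLW),
\begin{equation}\label{main_eq}
 \Box u=Q(\del u) \quad \text{in } \R^{1+n}, \qquad (u, \del_t u)|_{t=0}=(f, g).
\end{equation}
Here $\Box=\del_t^2-\Delta$, the unknown $u$ takes values in $\R^M$, $\del u=(\del_tu, \nabla u)$, and $Q$ is an $\R^M$-valued quadratic form with constant coefficients. By a \emph{solution} on a time interval $I$ we mean a distributional solution with $(u, \del_tu)\in C(I; H^1\times L^2)$, so the nonlinearity is always an ordinary integrable function. We ask how much regularity is needed for a solution to be determined by its data.

The dilations $u\mapsto u(\lambda t, \lambda x)$ preserve the equation and single out the critical Sobolev exponent $s_c=\frac n2$. Waves concentrated along a light ray produce a second exponent, $\frac{n+5}{4}$, and local well-posedness (LWP) in $H^s\times H^{s-1}$ is known for
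\[
 s>\max\left\{\frac n2, \frac{n+5}{4}\right\}.
\]
This is due to Tataru \cite{tataru} for $n\geq5$, to Zhou \cite{zhou4} for $n=4$, and to Ponce and Sideris \cite{PS} for $n=3$. For $n=2$, where the condition reads $s>\frac74$, it follows from Strichartz estimates (see \cite[Appendix A]{GT}).

One gets closer to scaling in the Fourier-Lebesgue spaces, whose norms are
\[
 \|f\|_{\FH^r_s}=\|\langle\xi\rangle^s\widehat f\,\|_{L^{r'}}, \qquad \frac1r+\frac1{r'}=1,
\]
and whose critical exponent is $\frac nr$. For $1<r\leq2$, Gr\"unrock \cite{grunrock} proved LWP in 3D when $s>1+\frac2r$, and Grigoryan and Tanguay \cite{GT} proved it in 2D when $s>1+\frac3{2r}$. The 2D range stays well above scaling. Lower regularities have been reached for null forms \cite{zhou, GN}, and for random data in 3D \cite{bringmann} (see \cite{CCMNS} for 2D).

On the negative side, Lindblad \cite{lindblad1, lindblad2} constructed counterexamples to local existence in 3D, and Liu and Wang \cite{LW} proved ill-posedness at $s=\frac{n+5}{4}$ for $n\leq5$. These results rest on instantaneous blow-up. They do not exhibit two solutions with the same data. The non-uniqueness results for semilinear wave equations that we know of, such as those for wave maps in \cite{STZ, widmayer}, concern solutions which are not more regular than scaling.

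Our main result determines the threshold for uniqueness in 2D.

\begin{theorem}\label{main_thm}
 Let $n=2$ and $s\geq1$. The following are equivalent.
\begin{enumerate}
 \item[(i)] For all $M$, $Q$, $T>0$ and $(f, g)$, the problem \eqref{main_eq} has at most one solution with $(u, \del_tu)\in C([0, T]; H^s\times H^{s-1})$.
 \item[(ii)] $s\geq\frac74$.
\end{enumerate}
\end{theorem}

The necessity of (ii) is the case $n=r=2$ of the next theorem.

\begin{theorem}\label{FL_thm}
 Let $n\geq2$, $1<r<\infty$ and $1\leq s<1+\frac{n+1}{2r}$. There are a system \eqref{main_eq} and compactly supported data which admit a one-parameter family of solutions with
\[
 (u, \del_tu)\in C([0, 1]; \FH^r_s\times\FH^r_{s-1}).
\]
No two of these solutions agree on any interval $[0, T]$, $T>0$.
\end{theorem}

\begin{remark}
 The line $s=1+\frac{n+1}{2r}$ is the boundary of the range in \cite{GT} for $n=2$ (see Figure 1), and of the range in \cite{grunrock} for $n=3$. For $r=2$ it is the LWP threshold in all dimensions $2\leq n\leq5$.
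\end{remark}

\begin{remark}
 The energy inequality gives uniqueness when $\del u\in L^1_tL^\infty_x$. Taking $s=1$ and $r\geq2$ in Theorem \ref{FL_thm} and using the Hausdorff-Young inequality, we see that $\del u\in C_tL^r_x$ is not sufficient for any finite $r$.
\end{remark}

\begin{remark}
 The systems are explicit, see \eqref{system}. The differences of the solutions are supported in the forward light cone of the origin, and can be made $C^k$ for any given $k$. The number of equations grows as $s$ approaches the threshold. We do not know whether one system works for all $s$ below it.
\end{remark}

\begin{figure}[ht]
\begin{tikzpicture}[x=7cm, y=1.9cm]
\fill[gray!35] (0.5,1) -- (1,2) -- (1,2.5) -- (0.5,1.75) -- cycle;
\draw[->] (0.25,0.6) -- (1.3,0.6) node[below] {$\frac1r$};
\draw[->] (0.25,0.6) -- (0.25,2.9) node[left] {$s$};
\draw[thick] (0.5,1.75) -- (1,2.5) node[right] {$s=1+\frac3{2r}$};
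\draw[dashed] (0.5,1) -- (1,2) node[right] {$s=\frac2r$};
\draw[gray, dotted] (0.5,2.8) -- (0.5,0.6) node[below, black] {$\frac12$};
\draw[gray, dotted] (1,2.8) -- (1,0.6) node[below, black] {$1$};
\draw[gray, dotted] (0.5,1) -- (0.25,1) node[left, black] {$1$};
\draw[gray, dotted] (0.5,1.75) -- (0.25,1.75) node[left, black] {$\frac74$};
\fill (0.5,1.75) circle (2pt);
\node at (0.68,2.45) {LWP};
\end{tikzpicture}
\caption{The case $n=2$, $1<r\leq2$. The shaded exponents are subcritical, yet uniqueness fails for them.}
\end{figure}

The data in Theorem \ref{FL_thm} are singular. Closer to scaling, uniqueness fails even for zero data and for scalar equations. Let $n=2$, and call $Q$ \emph{indefinite} if the origin is interior to the convex hull of the vectors
\[
 Q\big(e\otimes(1, -\omega)\big)\in\R^M, \qquad e\in\R^M, \quad \omega\in\mathbb S^1.
\]
For $M=1$ this says that $Q$ takes both signs on the light cone. Examples are $\del_tu\,\del_1u$ and $(\del_1u)^2-(\del_2u)^2$.

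\begin{theorem}\label{flex_thm}
 Let $n=2$. There is an absolute constant $\sigma>0$ such that the following hold.
\begin{enumerate}
 \item[(a)] If $Q$ is indefinite, then every nonempty open subset of $\R^{1+2}$ contains the support of a nonzero compactly supported solution with $(u, \del_tu)\in C(\R; H^{1+\sigma}\times H^\sigma)$.
 \item[(b)] If $Q$ is indefinite, then every compactly supported $(f, g)\in H^1\times L^2$ is the datum of infinitely many solutions on $[0, \infty)$.
 \item[(c)] If $M=1$ and $Q$ is not indefinite, then every bounded solution with compact support in $\R^{1+2}$ is zero.
\end{enumerate}
\end{theorem}

Our value of $\sigma$ is small and we have not tried to optimize it. None of our counterexamples satisfies the null condition.

The proof of Theorem \ref{FL_thm} places singular plane waves in the domain of dependence of a ball. This is Lindblad's device \cite{lindblad2}, with time reversed. On this background we construct a solution of a linear system which starts from nothing. Linear non-uniqueness is classical for weakly hyperbolic operators \cite{CJS} and across characteristic planes \cite[Theorem 8.6.7]{hormander}, and we borrow the Laplace superposition of the latter. Here, however, the principal part is $\Box$, the initial surface is spacelike, and the coefficients must be derivatives of free waves that are only barely unbounded. The new ingredient is a chain of damped equations, which turns such weak singularities into an effective coefficient that is not integrable.

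Theorem \ref{flex_thm} is proved by convex integration \cite{DS}, with concentrated building blocks in the spirit of \cite{BV, MS}. Part (b) is an analogue of Wiedemann's theorem \cite{wiedemann} for the Euler equations. Convex integration has been applied to quasilinear elastic waves with two speeds by Mao and Qu \cite{MQ}.

In Section \ref{sec2} we introduce the systems and reduce Theorem \ref{FL_thm} to a linear problem. Section \ref{sec3} contains the estimates for the Laplace-Fourier transform of this problem, which we then solve in Section \ref{sec4}. Theorem \ref{flex_thm} is proved in Section \ref{sec5}. Uniqueness in $H^{\frac74}$, which completes the proof of Theorem \ref{main_thm}, is shown in Appendix \ref{appA}.

\section{The system, reduction to a linear problem}\label{sec2}
Write $x=(x_1, y)$ with $y\in\R^{n-1}$, and use the null coordinates
\[
 p=\frac{t+x_1}2, \qquad q=\frac{t-x_1}2.
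\]
Then $\del_p=\del_t+\del_1$, $\del_q=\del_t-\del_1$ and $\Box=\del_p\del_q-\Delta_y$. The forward light cone is
\[
 \cC=\{|x|\leq t\}=\{p\geq0,\ q\geq0,\ |y|^2\leq4pq\}.
\]
For an integer $N\geq3$ we consider the following system of the form \eqref{main_eq}, with $N+4$ real unknowns $a, b, c, u_0, \dots, u_N$:
\begin{equation}\label{system}
\begin{aligned}
 \Box a&=\Box b=\Box c=0,\\
 \Box u_0&=\del_qc\,\del_pu_N,\\
 \Box u_j&=\del_qb\,\del_qu_{j-1}-\del_qa\,\del_qu_j, \qquad 1\leq j\leq N.
\end{aligned}
\end{equation}
The free waves $a, b, c$ come from the next lemma.

\begin{lemma}\label{background}
 Let $0\leq\nu<1$. There is a real free wave $w_\nu$ with compactly supported data such that
\[
 \del_qw_\nu=q^{-\nu} \qquad \text{in } \{|x|<t<1\},
\]
and $(w_\nu, \del_tw_\nu)\in C(\R; \FH^r_s\times\FH^r_{s-1})$ whenever $1<r<\infty$ and $1\leq s<1+\frac{n+1}{2r}-\nu$.
\end{lemma}

\begin{proof}
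 Choose $\beta\in C_c^\infty((\frac12, 2))$ with $\sum_{k\geq0}\beta(2^kq)=1$ for $0<q\leq1$, and $\zeta\in C_c^\infty(\R^{n-1})$ with $\zeta=1$ for $|y|\leq3$. On the slice $t=1$ put
\[
 \chi=\sum_{k\geq0}\beta(2^kq)\zeta(2^{k/2}y).
\]
In the ball $|x|<1$ we have $0<q<1$ and $|y|^2\leq4q$, so $\chi=1$ there. Let $w_\nu$ be the free wave with data
\[
 (w_\nu, \del_tw_\nu)|_{t=1}=\Big(\frac{q^{1-\nu}}{1-\nu}\,\chi,\ \frac{q^{-\nu}}2\,\chi\Big).
\]
In the unit ball these are the data of the plane wave $q^{1-\nu}/(1-\nu)$. By finite speed of propagation, the two waves agree in $\{|x|<t<1\}$.

The $k$-th term of the data has the form
\[
 \big(2^{k(\nu-1)}\Phi_0(2^kq, 2^{k/2}y),\ 2^{k\nu}\Phi_1(2^kq, 2^{k/2}y)\big)
\]
with fixed $\Phi_0, \Phi_1\in C_c^\infty$. By a change of variables, its norm in $\FH^r_s\times\FH^r_{s-1}$ is $O(2^{k(s-1+\nu-\frac{n+1}{2r})})$, which is summable. The free evolution is strongly continuous on this space, since $r'<\infty$.
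\end{proof}

We will take
\begin{equation}\label{abc}
 a=w_\epsilon, \qquad b=w_{\epsilon+\frac1N}, \qquad c=\kappa w_0.
\end{equation}
Inside the cone, the remaining equations in \eqref{system} become
\begin{equation}\label{linear}
\begin{aligned}
 \Box u_0&=\kappa\,\del_pu_N,\\
 \Box u_j&=q^{-\epsilon}\big(q^{-\frac1N}\del_qu_{j-1}-\del_qu_j\big), \qquad 1\leq j\leq N.
\end{aligned}
\end{equation}

The idea behind \eqref{linear} is as follows. For small $q$, the strong damping forces $\del_qu_j\approx q^{-1/N}\del_qu_{j-1}$, so that $\del_qu_N\approx q^{-1}\del_qu_0$. If the $y$ derivatives are ignored, the first equation reads $\del_qu_0=\kappa u_N$. Together these give $q\del_qu_N\approx\kappa u_N$, and this equation has the solution $q^\kappa$, which vanishes at $q=0$. The damping also prevents exponential growth of the components that oscillate rapidly in $p$. This will allow us to localize the solution to the cone.

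\begin{prop}\label{key}
 Let $N\geq3$ and $k\geq2$ be integers, and set
\[
 \kappa=n+3k+1, \qquad K=3^N\kappa, \qquad \epsilon=\frac1K.
\]
There is a real function $(u_0, \dots, u_N)\in C^k(\{t\leq1\})$, supported in $\cC$, which solves \eqref{linear} in $\{q>0\}$ and does not vanish identically in any neighborhood of the origin.
\end{prop}

\begin{proof}[Proof of Theorem \ref{FL_thm}]
 Choose $N\geq3$ with $\frac2N<1+\frac{n+1}{2r}-s$, and an integer $k>s+n+1$. Let $u_0, \dots, u_N$ be given by Proposition \ref{key}, and $a, b, c$ by \eqref{abc}. Since $\epsilon+\frac1N\leq\frac2N<\frac34$, Lemma \ref{background} places $a, b, c$, with their time derivatives, in both $C(\R; \FH^r_s\times\FH^r_{s-1})$ and $C(\R; H^1\times L^2)$. The $u_j$ belong to the same spaces on $[0, 1]$, being $C^k$ with bounded support. Their Cauchy data at $t=0$ are zero.

The derivatives of the $u_j$ up to second order vanish outside the interior of $\cC$. In the interior, \eqref{system} reduces to the linear system \eqref{linear}. Hence
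\[
 (a, b, c, \lambda u_0, \dots, \lambda u_N), \qquad \lambda\in\R,
\]
are solutions of \eqref{system} on $[0, 1]$ with the same data. Any two of them differ in every neighborhood of the origin.
\end{proof}

\section{Estimates for the transformed system}\label{sec3}
In this section and the next, implicit constants may depend on $n$, $N$, $k$ and on the number of derivatives taken. They do not depend on $z$, $\eta$, $\delta$ or $q$.

Put $d_j=1-\frac jN$. For $\re z\geq1$ and $\eta\in\R^{n-1}$, we look for solutions of \eqref{linear} in $0<q\leq1$ of the form
\begin{equation}\label{ansatz}
 u_j=e^{zp+i\eta\cdot y}\,q^{d_j}U_j(q).
\end{equation}
With the notation
\[
 \gamma=q^{-\epsilon}, \qquad \theta=\frac{\gamma}{z+\gamma}, \qquad m_0=\frac{|\eta|^2}{z}, \qquad m=\frac{|\eta|^2}{z+\gamma},
\]
the equations for $U=(U_0, \dots, U_N)$ are
\begin{equation}\label{ode}
\begin{aligned}
 U_0'+\frac1qU_0+m_0U_0&=\frac\kappa qU_N,\\
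 U_j'+\frac{d_j}qU_j+mU_j&=\theta\Big(U_{j-1}'+\frac{d_{j-1}}qU_{j-1}\Big), \qquad 1\leq j\leq N.
\end{aligned}
\end{equation}
Solving recursively for the derivatives, we get
\begin{equation}\label{ode2}
 qU_j'=-d_jU_j+\kappa\theta^jU_N-q\Big(\theta^jm_0U_0+m\sum_{i=1}^j\theta^{j-i}U_i\Big), \qquad 0\leq j\leq N.
\end{equation}

Since $\re z\geq1$ and $\gamma\geq1$, we have $\max\{|z|, \gamma\}\leq|z+\gamma|\leq2|z|\gamma$. Therefore
\begin{equation}\label{theta}
 |\theta|\leq1, \qquad |1-\theta|\leq\min\{1, |z|q^\epsilon\}, \qquad |m_0|, |m|\leq|\eta|^2,
\end{equation}
and
\begin{equation}\label{dissip}
 |m\theta|=\frac{|\eta|^2\gamma}{|z+\gamma|^2}\leq\re m, \qquad \min\{\re m_0, \re m\}\geq\frac{|\eta|^2q^\epsilon}{4|z|^2}.
\end{equation}
Moreover, $q\theta'=-\epsilon\theta(1-\theta)$ and $qm'=\epsilon\theta m$. Differentiating \eqref{ode2} repeatedly, we find that every solution satisfies
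\begin{equation}\label{derivs}
 |\del_q^lU|\lesssim q^{-l}\langle\eta\rangle^{2l}|U|, \qquad l\geq0.
\end{equation}

The point of the first lemma is that the growth exponent does not depend on $z$ or $\eta$.

\begin{lemma}\label{lyapunov}
 Every solution of \eqref{ode} satisfies, for $0<q_0\leq q\leq1$,
\[
 |U(q)|\lesssim\Big(\frac q{q_0}\Big)^K\exp\Big(-\frac{|\eta|^2(q^{1+\epsilon}-q_0^{1+\epsilon})}{16|z|^2}\Big)|U(q_0)|.
\]
\end{lemma}

\begin{proof}
 For $1\leq j\leq N$ let $Z_j=U_j-\theta U_{j-1}$. By \eqref{ode},
\[
 Z_j'+\Big(m+\frac{d_j}q\Big)Z_j=\Big(\frac\theta{Nq}-\theta'-m\theta\Big)U_{j-1}.
\]
Using $d_j\geq0$, \eqref{theta} and \eqref{dissip}, we obtain, almost everywhere,
\begin{equation}\label{Z_ineq}
 |Z_j|'\leq-\re m\,|Z_j|+\Big(\re m+\frac2q\Big)|U_{j-1}|.
\end{equation}
Consider the locally Lipschitz function
\[
 \cL=\max\Big\{|U_0|,\ \max_{1\leq j\leq N}\frac{|Z_j|}{2\cdot3^{j-1}}\Big\}.
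\]
From $|U_j|\leq|Z_j|+|U_{j-1}|$ and induction, $|U_j|\leq3^j\cL$. In particular $\cL\sim|U|$.

At almost every $q$, the derivative of $\cL$ equals the derivative of a term which attains the maximum. If this term is $|U_0|$, the first equation in \eqref{ode} gives
\[
 \cL'\leq\Big(\frac{3^N\kappa}q-\re m_0\Big)\cL.
\]
If it is the term containing $Z_j$, then $|U_{j-1}|\leq\frac12|Z_j|$, and \eqref{Z_ineq} gives
\[
 \cL'\leq\Big(\frac1q-\frac12\re m\Big)\cL.
\]
In both cases, by \eqref{dissip},
\[
 \cL'\leq\Big(\frac Kq-\frac{|\eta|^2q^\epsilon}{8|z|^2}\Big)\cL.
\]
Integrating from $q_0$ to $q$ proves the lemma.
\end{proof}

For $0<\delta<\frac12$, let $U^\delta(q; z, \eta)$ be the solution of \eqref{ode} on $[\delta, 1]$ with
\[
 U^\delta(\delta; z, \eta)=(0, \dots, 0, \delta^\kappa).
\]
It is holomorphic in $z$ and smooth in $\eta$.

\begin{lemma}\label{uniform}
 For $2\delta\leq q\leq1$,
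\[
 |U^\delta(q; z, \eta)|\lesssim q^{\kappa-1}|z|^{K^2}\exp\Big(-\frac{q^2|\eta|^2}{64|z|^2}\Big).
\]
\end{lemma}

\begin{proof}
 Set
\[
 q_*=\min\{|z|^{-K}, |\eta|^{-2}\}, \qquad X=\frac{|\eta|^2q^{1+\epsilon}}{|z|^2}\geq\frac{q^2|\eta|^2}{|z|^2}.
\]

\noindent$\bullet$\quad\textbf{The case $q\leq q_*$.} Write \eqref{ode2} as $qU'=(A+R(q))U$, where
\[
 (AU)_j=-d_jU_j+\kappa U_N.
\]
By \eqref{theta}, $|R(q)|\lesssim|z|q^\epsilon+|\eta|^2q$, and so $\int_0^{q_*}|R(q)|\frac{dq}q\lesssim1$. The matrix $A$ is triangular, with the distinct eigenvalues $-d_0, \dots, -d_{N-1}$ and $\kappa$. Hence $|e^{\tau A}|\lesssim e^{\kappa\tau}$ for $\tau\geq0$. Duhamel's formula in the variable $\log q$ and Gronwall's inequality now give
\begin{equation}\label{small_q}
 |U^\delta(q)|\lesssim q^\kappa \qquad \text{for } \delta\leq q\leq q_*.
\end{equation}
This suffices, because $X\leq1$ in this case.

\noindent$\bullet$\quad\textbf{The case $q>q_*$.} We apply Lemma \ref{lyapunov} with $q_0=\max\{\delta, q_*\}$. By \eqref{small_q} or by the initial condition, $|U^\delta(q_0)|\lesssim q_0^\kappa\leq q^\kappa$. Either $q_0\leq q/2$ or $q_0|\eta|^2\leq1$, so the exponential factor is $O(e^{-X/32})$. Finally,
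\[
 \frac q{q_0}\leq|z|^K+q|\eta|^2\leq|z|^Kq^{-\epsilon}(1+X).
\]
Since $\epsilon K=1$, we conclude that
\[
 |U^\delta(q)|\lesssim q^{\kappa-1}|z|^{K^2}(1+X)^Ke^{-X/32}\lesssim q^{\kappa-1}|z|^{K^2}e^{-X/64}. \qedhere
\]
\end{proof}

\section{The proof of Proposition \ref{key}}\label{sec4}
Fix $\psi\in C_c^\infty(\R^{n-1})$, supported in the unit ball, with $\widehat\psi(0)=\int\psi=1$. We use the bound $|e^{-\sqrt z}|\leq e^{-\sqrt{|z|/2}}$ for $\re z\geq1$, and the classical formula
\[
 G(p):=\frac1{2\pi i}\int_{\re z=1}e^{zp-\sqrt z}\,dz=\frac{e^{-1/(4p)}}{2\sqrt\pi\,p^{3/2}}>0, \qquad p>0.
\]
For $\delta\leq q\leq1$ define
\begin{equation}\label{superpos}
 u_j^\delta(p, q, y)=\frac{q^{d_j}}{(2\pi)^ni}\int_{\re z=1}\int_{\R^{n-1}}e^{zp-\sqrt z+i\eta\cdot y}\,\widehat\psi(\delta\eta)\,U_j^\delta(q; z, \eta)\,d\eta\,dz.
\end{equation}
For fixed $\delta$, Lemma \ref{lyapunov} bounds $U^\delta$ uniformly in $q$, $z$ and $\eta$. Together with \eqref{derivs}, this shows that $u^\delta$ is smooth on $\{\delta\leq q\leq1\}$. It solves \eqref{linear}, being a superposition of the solutions \eqref{ansatz}.

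\medskip
\noindent$\bullet$\quad\textbf{The support.} If $p\leq0$, we move the line of integration to $\re z\to+\infty$ and find $u^\delta=0$. On the null plane $q=\delta$ we have
\[
 u_j^\delta=0 \quad (j<N), \qquad u_N^\delta=\delta^{\kappa+1-n}G(p)\psi(y/\delta),
\]
which vanishes unless $p\geq0$ and $|y|\leq\delta$.

Let $\cC_\delta$ be the union of the translates of $\cC$ by vectors of length at most $\delta$ in the $y$ directions. This closed set contains the support of the trace of $u^\delta$ on $q=\delta$. It also contains the forward light cone of each of its points.

Take a point outside $\cC_\delta$ with $p>0$ and $\delta<q\leq1$. Its backward light cone misses $\cC_\delta$. Let $D$ be the part of this backward cone where $p\geq0$ and $q\geq\delta$. The set $D$ is compact, the coefficients of \eqref{linear} are bounded on it, and $u^\delta$ vanishes on its two past faces $p=0$ and $q=\delta$. These faces are null, so the energy flux through them involves only tangential derivatives, and is zero. The energy identity on $D$ and Gronwall's inequality in $t$ give $\del u^\delta=0$, and hence $u^\delta=0$, in $D$. Thus
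\begin{equation}\label{support}
 \supp u^\delta\subset\cC_\delta.
\end{equation}

\medskip
\noindent$\bullet$\quad\textbf{The limit $\delta\to0$.} We have
\[
 \int_{\R^{n-1}}\langle\eta\rangle^{2l}\exp\Big(-\frac{q^2|\eta|^2}{64|z|^2}\Big)d\eta\lesssim\Big(\frac{|z|}q\Big)^{2l+n-1},
\]
and $e^{-\sqrt z}$ absorbs every power of $|z|$. Hence Lemma \ref{uniform} and \eqref{derivs} imply, for every multi-index $\alpha$,
\begin{equation}\label{flat}
 |\del^\alpha u^\delta|\lesssim e^p\,q^{\kappa-n-3|\alpha|} \qquad \text{for } 2\delta\leq q\leq1.
\end{equation}
By the Arzel\`a-Ascoli theorem, along some sequence $\delta\to0$ the functions $u^\delta$ and all their derivatives converge locally uniformly on $\{0<q\leq1\}$. The limit $u$ solves \eqref{linear}, satisfies \eqref{flat}, and is supported in $\cC$ by \eqref{support}.

Since $\kappa=n+3k+1$, the derivatives of $u$ of order at most $k$ are $O(e^pq)$. The extension of $u$ by zero to $q\leq0$ is therefore $C^k$. The remaining points of $\{t\leq1\}$ have $q>1$ and $p<0$, and we set $u=0$ there too. This gives a $C^k$ function on $\{t\leq1\}$, supported in $\cC$.

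\medskip
\noindent$\bullet$\quad\textbf{The limit is not zero.} When $\eta=0$, the last equation in \eqref{ode2} is $qU_N'=\kappa\theta^NU_N$. Integrating \eqref{superpos} in $y$, we get
\[
 q^{-\kappa}\int u_N^\delta(p, q, y)\,dy=\frac1{2\pi i}\int_{\re z=1}e^{zp-\sqrt z}\exp\Big(\kappa\int_\delta^q\big(\theta(q')^N-1\big)\frac{dq'}{q'}\Big)dz.
\]
By \eqref{theta}, the last exponential has modulus at most one, and its exponent is $O(|z|q^\epsilon)$. We let $\delta\to0$, using \eqref{support} on the left, and then let $q\to0$. Dominated convergence gives
\[
 \lim_{q\to0}q^{-\kappa}\int u_N(p, q, y)\,dy=G(p)>0 \qquad \text{for every } p>0.
\]
So $\re u_N$ is nonzero at points of $\cC$ with $t=p+q$ arbitrarily small. The coefficients of \eqref{linear} are real, and $\re u$ has all the required properties. \qed

\section{The proof of Theorem \ref{flex_thm}}\label{sec5}
In this section $n=2$. We write $\|\cdot\|_1$ and $\|\cdot\|_2$ for the norms of $L^\infty_tL^1_x$ and $L^\infty_tL^2_x$, and
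\[
 E[u]=\Box u-Q(\del u)
\]
for the error of an approximate solution. Parts (a) and (b) rest on the following proposition.

\begin{prop}\label{hprinciple}
 There is an absolute constant $\sigma>0$ with the following property. Let $Q$ be indefinite, let $\Omega\subset\R^{1+2}$ be bounded and open, and let $\bar u$ be smooth near $\overline\Omega$, with $E[\bar u]|_\Omega$ compactly supported in $\Omega$. For every $\varepsilon>0$ there is $W$, compactly supported in $\Omega$, with $(W, \del_tW)\in C(\R; H^{1+\sigma}\times H^\sigma)$, such that $E[\bar u+W]=0$ in $\Omega$ and
\[
 \|W\|_{L^\infty}\leq\varepsilon, \qquad \|\del W\|_2\leq C_Q\big\|E[\bar u]|_\Omega\big\|_1^{1/2}+\varepsilon.
\]
The constant $C_Q$ depends only on $Q$.
\end{prop}

We first fix some algebraic notation. Since $Q$ is indefinite, the origin is interior to the convex hull of finitely many vectors
\[
 v_j=Q\big(e_j\otimes(1, -\omega_j)\big).
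\]
This property is stable under perturbation, so we may assume that no two of the $\omega_j$ are parallel. There are linear forms $L_j$ with $\sum L_j(F)v_j=F$ for all $F\in\R^M$, and numbers $c_j>0$ with $\sum c_jv_j=0$. After multiplying the $c_j$ by a large constant, the functions $\Gamma_j=(c_j+L_j)^{1/2}$ are smooth on $\{|F|\leq1\}$, and
\begin{equation}\label{Gamma}
 \sum_j\Gamma_j(F)^2v_j=F.
\end{equation}

The next lemma is one step of the iteration. All functions in it are restricted to $\Omega$.

\begin{lemma}\label{step}
 There are an absolute constant $B\geq2$ and a constant $C=C(Q, \Omega)$ such that the following holds for all $\Lambda\geq C$. Suppose that $u$ is smooth, $\|u\|_{C^3(\Omega)}\leq\Lambda$, and the $\Lambda^{-1}$-neighborhood of $\supp E[u]$ lies in $\Omega$. Then there is a smooth $W$, compactly supported in this neighborhood, with
\begin{align*}
 \|u+W\|_{C^3(\Omega)}&\leq\Lambda^B, & \|E[u+W]\|_1&\leq C\Lambda^{-1},\\
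 \|W\|_{L^\infty}&\leq C\Lambda^{-1}, & \|\del W\|_2^2&\leq C_Q^2\|E[u]\|_1+C\Lambda^{-1}.
\end{align*}
\end{lemma}

\begin{proof}
 Implicit constants depend on $Q$ and $\Omega$. The letter $A$ denotes an absolute constant, which may increase from line to line.

\medskip
\noindent$\bullet$\quad\textbf{The amplitudes.} Let $F$ be the space-time mollification of $E[u]$ at scale $\Lambda^{-3}$. Since $\|E[u]\|_{C^1}\lesssim\Lambda^2$, we have $\|E[u]-F\|_1\lesssim\Lambda^{-1}$. Take a cutoff $0\leq\chi\leq1$, equal to one on $\supp F$ and compactly supported in the given neighborhood, with $\|\chi\|_{C^3}\lesssim\Lambda^3$. Put
\[
 \rho=(\Lambda^{-2}+|F|^2)^{1/2}, \qquad a_j=\chi\,\rho^{1/2}\,\Gamma_j(F/\rho).
\]
By \eqref{Gamma},
\begin{equation}\label{ampl}
 \sum_ja_j^2v_j=F, \qquad a_j^2\leq C(Q)\,(|F|+\Lambda^{-1}), \qquad \|a_j\|_{C^3}\lesssim\Lambda^A.
\end{equation}

\medskip
\noindent$\bullet$\quad\textbf{The perturbation.} For a large parameter $\lambda$ we choose smooth $1$-periodic functions $\phi$, $\Psi$, $h$, $H$ as follows. The function $\phi$ is supported in $[0, \lambda^{-1}]+\mathbb Z$, with $\int_0^1\phi^2=1$ and $|\phi^{(l)}|\lesssim\lambda^{l+1/2}$. The function $\Psi$ solves $\Psi''=\phi^2-1$, with $|\Psi|+|\Psi'|\lesssim1$. The function $h$ is a smoothed square wave: it has mean zero, $|h|\leq1$, $|h^{(l)}|\lesssim\lambda^l$, and $h^2=1$ outside a set of measure $O(\lambda^{-1})$ in each period. Finally, $H'=h$ and $|H|\leq1$.

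Let $y_j=\omega_j^\perp\cdot x$ and $\xi_j=t-\omega_j\cdot x$. We write $\phi_j$, $\Psi_j$ for the values of $\phi$, $\Psi$ at $\lambda y_j$, and $h_j$, $H_j$ for the values of $h$, $H$ at $\lambda^4\xi_j$. Define
\[
 W=W^{(1)}+W^{(2)}, \qquad W^{(1)}=\lambda^{-4}\sum_ja_j\phi_jH_j\,e_j, \qquad W^{(2)}=-\lambda^{-2}\sum_ja_j^2\Psi_j\,v_j.
\]
Thus $W^{(1)}$ consists of thin beams of light, and $W^{(2)}$ compensates for the oscillation of their intensity. On $\Omega$ we have
\begin{equation}\label{phi}
 \|\nabla^l\phi_j\|_1\lesssim\lambda^{2l-1/2}, \qquad \|\nabla^l\phi_j\|_2\lesssim\lambda^{2l}.
\end{equation}
The pairs $(y_i, y_j)$, $i\neq j$, and $(y_j, \xi_j)$ are affine coordinates on each time slice. By Fubini's theorem,
\begin{equation}\label{cross}
 \|\phi_i\phi_j\|_1\lesssim\lambda^{-1} \quad (i\neq j), \qquad \|\phi_j^2(1-h_j^2)\|_1\lesssim\lambda^{-1}.
\end{equation}

\medskip
\noindent$\bullet$\quad\textbf{The estimates.} The main part of $\del W$ is
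\[
 P=\sum_ja_j\phi_jh_j\,e_j\otimes(1, -\omega_j).
\]
Indeed, \eqref{ampl} and \eqref{phi} give
\begin{equation}\label{P}
 \|\del W-P\|_2\lesssim\Lambda^A\lambda^{-1}, \qquad \|P\|_1\lesssim\Lambda^A\lambda^{-1/2}, \qquad \|P\|_2\lesssim\Lambda^A.
\end{equation}
Write $\approx$ for equality up to a term with $\|\cdot\|_1\lesssim\Lambda^A\lambda^{-1/2}$. From $|\del u|\lesssim\Lambda$, \eqref{P} and \eqref{cross},
\[
 Q(\del u+\del W)-Q(\del u)\approx Q(P)\approx\sum_ja_j^2\phi_j^2v_j.
\]
Since $\Box H_j=0$ and $(\del_t+\omega_j\cdot\nabla)\phi_j=0$, we get from \eqref{phi}
\[
 \Box W^{(1)}=\sum_j\Big(2\phi_jh_j\,(\del_t+\omega_j\cdot\nabla)a_j+\lambda^{-4}H_j\,\Box(a_j\phi_j)\Big)e_j\approx0.
\]
Since $\Box\Psi_j=-\lambda^2(\phi_j^2-1)$ and $|\del\Psi_j|\lesssim\lambda$,
\[
 \Box W^{(2)}\approx\sum_ja_j^2(\phi_j^2-1)v_j.
\]
Combining the last three relations with \eqref{ampl}, we find
\[
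 E[u+W]\approx E[u]-F.
\]
Integration by parts gives, at each time,
\[
 \int a_j^2\phi_j^2\,dx=\int a_j^2\,dx+\lambda^{-2}\int\Psi_j\,\Delta(a_j^2)\,dx.
\]
With \eqref{ampl} and \eqref{P}, this yields
\[
 \|\del W\|_2^2\leq C_Q^2\|E[u]\|_1+O(\Lambda^{-1}+\Lambda^A\lambda^{-1}).
\]
Lastly, $\|W\|_{L^\infty}\lesssim\Lambda^A\lambda^{-2}$ and $\|W\|_{C^3}\lesssim\Lambda^A\lambda^A$. We now fix $A$ and choose $\lambda=\Lambda^{2A+2}$. All four bounds follow.
\end{proof}

\begin{proof}[Proof of Proposition \ref{hprinciple}]
 Let $\Lambda_l=\Lambda_0^{B^l}$. Take $\Lambda_0\geq\max\{C, \|\bar u\|_{C^3(\Omega)}\}$ so large that $\sum\Lambda_l^{-1}$ is less than the distance from $\supp E[\bar u]$ to $\del\Omega$. Starting from $\bar u$, apply Lemma \ref{step} successively with $\Lambda=\Lambda_0, \Lambda_1, \dots$. This produces $W_0, W_1, \dots$, supported in a fixed compact subset of $\Omega$. For $l\geq1$,
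\[
 \|\del W_l\|_2\lesssim\Lambda_{l-1}^{-1/2}, \qquad \|\del W_l\|_{L^\infty_tH^1_x}\lesssim\Lambda_{l+1}=\Lambda_{l-1}^{B^2}.
\]
By interpolation, $\sum\del W_l$ converges in $C(\R; H^\sigma)$ for $\sigma=1/(4B^2)$. Also $W=\sum W_l$ converges uniformly. The errors tend to zero in $L^\infty_tL^1_x$, so $E[\bar u+W]=0$. The two stated bounds hold if $\Lambda_0$ is large enough in terms of $\varepsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{flex_thm}]
 (a) Let $\Omega$ be a ball in the given open set. Apply Proposition \ref{hprinciple} to a nonzero $\bar u\in C_c^\infty(\Omega)$, with $\varepsilon<\|\bar u\|_{L^\infty}$.

\medskip
(b) We first construct an approximate solution whose error tends to zero at $t=0$. Let $F_0=Q(g, \nabla f)\in L^1$, and let $F(t)$ be its mollification at scale $\sqrt t$. Then $\|F(t)\|_{L^2}\lesssim t^{-1/2}$, so the solution of $\Box w=F$ with data $(f, g)$ satisfies $(w, \del_tw)\in C([0, 1]; H^1\times L^2)$. Let $w_l$ be spatial mollifications of $w$, at scales tending to zero, with
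\[
 \|w_l-w\|_2+\|\del(w_l-w)\|_2\leq8^{-l} \qquad \text{on } [0, 1].
\]
With $\beta$ as in the proof of Lemma \ref{background}, put
\[
 \bar u=\sum_{l\geq2}\beta(2^lt)\,w_l.
\]
This function is smooth for $t>0$, has bounded support, vanishes for $t\geq\frac12$, and attains the data $(f, g)$ in $H^1\times L^2$. For small $t$ the cutoffs sum to one, so the terms of $\Box\bar u$ in which they are differentiated are $O(t)$ in $L^2$. Therefore $\Box\bar u(t)$ and $Q(\del\bar u(t))$ both tend to $F_0$ in $L^1$, and
\begin{equation}\label{E_small}
 \|E[\bar u](t)\|_{L^1}\to0 \qquad \text{as } t\to0.
\end{equation}

Next we remove the error near the times $t_l=2^{-l}$, $l\geq1$. Let $\tilde u_l$ be the local classical solution with the same Cauchy data as $\bar u$ at $t_l$. By Taylor's formula,
\[
 \tilde u_l-\bar u=-\tfrac12(t-t_l)^2E[\bar u](t_l)+(t-t_l)^3R_l
\]
with $R_l$ smooth. Add to $\bar u$ the function $\chi((t-t_l)/\tau_l)(\tilde u_l-\bar u)$, where $\chi\in C_c^\infty(\R)$ equals one near zero. The error then vanishes near $t_l$. The modification changes $\bar u$ and $\del\bar u$ by $O_l(\tau_l)$, and changes the error by at most $C_\chi|E[\bar u](t_l)|+O_l(\tau_l)$. For small enough $\tau_l$, the data and \eqref{E_small} are preserved.

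Now apply Proposition \ref{hprinciple}, with $\varepsilon\leq2^{-l}$, in each cylinder $(2^{-l-1}, 2^{-l})\times\{|x|<R\}$, $l\geq0$, where $R$ is large. We obtain a solution for $t>0$. By \eqref{E_small} the corrections tend to zero in $H^1\times L^2$ as $t\to0$, so it has the data $(f, g)$. It vanishes for $t\geq1$, and adding the solutions of part (a) supported in $t>1$ gives infinitely many others.

\medskip
(c) Replacing $u$ by $-u$ if necessary, we may assume $Q\geq0$ on the light cone. Let $Q_0(\del u)=(\del_tu)^2-|\nabla u|^2$. Finsler's lemma \cite{finsler} states that a quadratic form which is nonnegative on the zero set of a form $Q_0$ taking both signs becomes nonnegative everywhere after adding a suitable real multiple of $Q_0$. So $Q+cQ_0\geq0$ for some $c\in\R$.

Let $w=(e^{cu}-1)/c$, or $w=u$ if $c=0$. Since $u\in H^1\cap L^\infty(\R^{1+2})$ and $\Box u\in L^1$, we may test the equation with $e^{cu}\varphi$, $\varphi\in C_c^\infty$. This gives
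\[
 \Box w=e^{cu}(Q+cQ_0)(\del u)\geq0.
\]
The function $w$ has compact support, so $\int\Box w=0$. Hence $\Box w=0$, and therefore $w=0$ and $u=0$.
\end{proof}

\appendix

\section{Uniqueness in $H^{\frac74}$}\label{appA}
We prove that (ii) implies (i) in Theorem \ref{main_thm}. At $s=\frac74$ the Strichartz estimates do not give $\del u\in L^1_tL^\infty_x$. Applying them on short time intervals, as in \cite{BC}, we show that this norm diverges slowly enough for an argument of Yudovich type \cite{yudovich}.

Let $n=2$, and let $P_j$, $j\geq0$, be inhomogeneous Littlewood-Paley projections. If $|I|\leq1$ and $t_0\in I$, then
\begin{equation}\label{strichartz}
 \|P_j\del u\|_{L^4(I; L^\infty)}\lesssim2^{\frac{3j}4}\big(\|P_j\del u(t_0)\|_{L^2}+\|P_j\Box u\|_{L^1(I; L^2)}\big).
\end{equation}
For $j\geq1$ this is the frequency localized Strichartz estimate, which follows from \cite[Theorem 1.2]{KT} with decay rate $\frac12$. For $j=0$ it follows from the energy and Bernstein inequalities.

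\begin{lemma}\label{log_bound}
 Let $T\leq1$, and let $u$ be a solution with $v=\del u\in L^\infty([0, T]; H^{\frac34})$. Then, for $k\geq1$,
\[
 A_k:=\sum_{j\leq k}\|P_jv\|_{L^1([0, T]; L^\infty)}\leq Ck^{\frac23},
\]
where $C$ depends on $u$, $Q$ and $T$.
\end{lemma}

\begin{proof}
 Put $c_j(t)=2^{3j/4}\|P_jv(t)\|_{L^2}$ and $b_k(t)=\sum_{j\leq k}\|P_jv(t)\|_{L^\infty}$. Then $\sum_jc_j^2\lesssim1$, so that $\sum_{j\leq k}c_j\lesssim\sqrt k$. Bernstein's inequality gives $A_k\lesssim2^{k/4}$, and hence
\[
 S_k:=\sup_{i\geq k}2^{(k-i)/2}A_i<\infty.
\]

Write $Q(v)=\sum_i\big(Q(P_{\leq i}v)-Q(P_{<i}v)\big)$. The $i$-th term has frequency $O(2^i)$ and $L^2$ norm $O(2^{-3i/4}c_ib_i)$. Therefore
\[
 \sum_{j\leq k}2^{\frac{3j}4}\|P_jQ(v)\|_{L^2}\lesssim\sqrt k\,b_k+\sum_{i>k}2^{\frac34(k-i)}b_i.
\]
The integral of the right side over $[0, T]$ is $O(\sqrt k\,S_k)$.

Divide $[0, T]$ into intervals of equal length $\tau$. On each of them use H\"older's inequality in time and \eqref{strichartz}, averaged over $t_0$. Summing over the intervals and over $j\leq k$, we obtain
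\[
 A_k\lesssim\tau^{-\frac14}\sqrt k+\tau^{\frac34}\sqrt k\,S_k.
\]
Choose $\tau$ comparable to a sufficiently small multiple of $k^{-2/3}$. Then $A_k\leq Ck^{2/3}+\frac12S_k$ for every $k\geq1$. Since $2^{(k-i)/2}S_i\leq S_k$ for $i\geq k$, it follows that $S_k\leq C'k^{2/3}+\frac12S_k$. Hence $A_k\leq S_k\leq2C'k^{2/3}$.
\end{proof}

Now let $u$ and $\tilde u$ be two solutions with the same data, whose gradients $v$ and $\tilde v$ lie in $L^\infty([0, T]; H^{\frac34})$. We may assume $T\leq1$. Let $e(t)=\|(v-\tilde v)(t)\|_{L^2}$. We have $|Q(v)-Q(\tilde v)|\lesssim|v+\tilde v||v-\tilde v|$. By Sobolev embedding,
\[
 \|v-\tilde v\|_{L^4}\lesssim1, \qquad \|P_{>k}(v+\tilde v)\|_{L^4}\lesssim2^{-k/4}.
\]
The energy inequality thus gives, for every $k\geq1$,
\[
 e(t)\lesssim2^{-k/4}+\int_0^t\|P_{\leq k}(v+\tilde v)(t')\|_{L^\infty}\,e(t')\,dt'.
\]
By Gronwall's inequality and Lemma \ref{log_bound}, $e(t)\lesssim2^{-k/4}\exp(Ck^{2/3})$. Letting $k\to\infty$ we get $e=0$, and so $u=\tilde u$. \qed

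\end{document}
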